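\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\B}{\mathcal{B}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Continuity in fully anisotropic problems]{Continuity of bounded solutions\\ to fully anisotropic elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
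We prove De Giorgi's continuity theorem for nonlinear elliptic equations and scalar variational integrals whose growth is governed by an arbitrary $n$-dimensional $N$-function satisfying the $\nabla_2$-condition near infinity. There is no restriction on the amount of anisotropy, no upper bound on the growth, and no splitting or differentiability assumption. The dependence on the space variable is only required to be continuous. Every bounded solution is shown to be continuous, provided that the datum fulfills the optimal integrability condition known to ensure boundedness in the Dirichlet problem. H\"older continuity is obtained under the $\Delta_2$-condition, however far apart the lower and upper growth exponents are. A Liouville theorem follows as well.
\end{abstract}

\maketitle

\section{Introduction}

We study the interior continuity of solutions to the equation
\begin{equation}\label{eq}
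-\dv a(x,\nabla u)=f\qquad\text{in }\om,
\end{equation}
and of local minimizers of the functional
\begin{equation}\label{fun}
\int_\om \big(F(x,\nabla u)-fu\big)\,dx.
\end{equation}
Here $\om$ is an open set in $\rn$, $n\ge2$, $a$ and $F$ are Carath\'eodory functions, and $f\in L^1(\om)$.

The growth in the gradient is prescribed by an $N$-function $\Phi:\rn\to[0,\infty)$, which may behave in unrelated ways along different directions. Fix constants $L\ge2$ and $\kappa\ge0$, and a non-decreasing function $\omega\ge0$ with $\omega(0^+)=0$. For equation \eqref{eq} we assume that, for all $x,y\in\om$ and $\xi,\eta\in\rn$,
\begin{gather}
a(x,\xi)\cdot\xi\ge\Phi(\xi),\qquad \widetilde\Phi\big(\tfrac2L\,a(x,\xi)\big)\le a(x,\xi)\cdot\xi+\kappa,\label{a1}\\
\big(a(x,\xi)-a(y,\eta)\big)\cdot(\xi-\eta)\ge-\omega(|x-y|)\big(a(x,\xi)\cdot\xi+a(y,\eta)\cdot\eta\big)-\kappa,\label{a2}
\end{gather}
where $\widetilde\Phi$ is the Young conjugate of $\Phi$. Condition \eqref{a2} holds for every monotone field independent of $x$. In general, it combines monotonicity with continuity in $x$. For the functional \eqref{fun} we assume that
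\begin{equation}\label{F}
\Phi(\xi)\le F(x,\xi)\le\Phi(L\xi)+\kappa,\qquad F(x,\xi)\le\big(1+\omega(|x-y|)\big)F(y,\xi)+\kappa .
\end{equation}
The integrand need not be convex or differentiable. The only hypothesis on the $N$-function $\Phi$ is the $\nabla_2$-condition near infinity. After enlarging $L$ and $\kappa$, it reads
\begin{equation}\label{nabla}
\Phi(s\xi)\le Ls^p\,\Phi(\xi)+\kappa\qquad\text{for }0<s\le1\text{ and }\xi\in\rn,
\end{equation}
with some $p>1$.

Alberico, Chlebicka, Cianchi and Zatorska-Goldstein \cite{ACCZ} developed an existence theory for the Dirichlet problem with fully anisotropic growth. Building on \cite{Ci2}, they also gave an optimal condition on $f$ for the weak solution to be bounded. Local boundedness of minimizers was studied in \cite{Ci1}. The next question is whether bounded solutions are continuous. For isotropic growth this is the theorem of De Giorgi \cite{DG}, as extended in \cite{GG,Li}, on which finer regularity and nonlinear potential theory rest.

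We give an affirmative answer. Under the assumptions above, \emph{every bounded solution is continuous}, as soon as $f$ satisfies the condition of \cite{ACCZ} (Theorem \ref{thm:cont}). If $\Phi$ also satisfies the $\Delta_2$-condition, and $f$ is slightly more integrable, bounded solutions are H\"older continuous (Theorem \ref{thm:hold}). The examples of Giaquinta \cite{Gi} and Marcellini \cite{Ma} show that strong anisotropy allows for unbounded minimizers. By our result, unboundedness is the only way in which continuity can fail. As far as we know, the result is new even for minimizers of $\int\Phi(\nabla u)\,dx$ with $\Phi$ smooth, strictly convex and of polynomial growth.

The available interior results rely either on a bound for the anisotropy or on a special structure. For integrands with $(p,q)$-growth, which obey
\[
|\xi|^p\le F(\xi)\le c\,(1+|\xi|^q)
\]
together with corresponding bounds on the Hessian, Lipschitz continuity is known when $q/p$ is close to $1$ \cite{Ma,BS}. For bounded minimizers this restriction is replaced by one on $q-p$ \cite{Ch,CKP}.

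For the orthotropic integrand
\begin{equation}\label{ortho}
\sum_{i=1}^n|\xi_i|^{p_i},
\end{equation}
bounded minimizers are locally Lipschitz if all $p_i\ge2$ \cite{BB}, or if all $p_i\le2$ \cite{BBL}. Continuity of their gradient is addressed in \cite{GLWZ}. These results exploit the split form of the differentiated equation. Rougher operators with growth \eqref{ortho} have been treated under restrictions on the exponents, see for instance \cite{LS,DGV}, and \cite{BK} for non-divergence form. For general convex integrands, continuity can be inherited from the boundary datum by comparing a minimizer with its translates, see \cite{Bo} and the references there. That argument is global, and does not apply to a rough right-hand side.

Let us describe the proof. As usual in anisotropic problems, De Giorgi's iteration works in balls whose shape depends on the size of the solution. Lowering the size changes the shape, and this obstructs the classical expansion of positivity. We blow up at a hypothetical discontinuity and obtain a function $0\le u\le1$ on $\rn$ that jumps from $0$ to $1$ at the origin. Three facts are then combined.

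First, the infimum of any family of translates of $u$ satisfies the same energy inequality as $u$. This is a limiting form of the classical lattice property of supersolutions \cite{HKM,KM}. Second, if $u$ is bounded away from zero near a whole subspace, then its positivity spreads along at least one more direction. Third, positivity along a subspace becomes uniform on passing to a minimal set of the translation flow, in the sense of Birkhoff (see \cite{Fu}). The last two facts are used in turn, and extend the jump from a point to a line, to a plane, and so on, until the energy inequality is contradicted.

\section{Function spaces}

We write $B_r(x)$ for Euclidean balls, $B_r=B_r(0)$, and $n'=\frac n{n-1}$. Suprema, infima and oscillations of measurable functions over sets are understood in the essential sense. We set $w_*(x)=\lim_{r\to0}\inf_{B_r(x)}w$.

\subsection{Anisotropic $N$-functions}

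An \emph{$N$-function} is an even convex function $\Phi:\rn\to[0,\infty)$, vanishing only at $0$, such that $\Phi(\xi)/|\xi|$ tends to $0$ as $\xi\to0$ and to $\infty$ as $|\xi|\to\infty$. Its Young conjugate is $\widetilde\Phi(\sigma)=\sup_\xi(\sigma\cdot\xi-\Phi(\xi))$. The $\nabla_2$-condition near infinity means that $\Phi(2\xi)\ge2^p\Phi(\xi)$ for some $p>1$ and large $|\xi|$. Iterating it gives \eqref{nabla}. The $\Delta_2$-condition near infinity means that
\begin{equation}\label{delta}
\Phi(2\xi)\le c_1\Phi(\xi)\qquad\text{for some $c_1\ge2$ and large }|\xi|.
\end{equation}

For $t>0$, let $K_t=\{\Phi\le t\}$, and let $\|\cdot\|_t$ be the norm whose closed unit ball is $K_t$. By convexity,
\begin{equation}\label{gauge}
\|\xi\|_t\le1+\Phi(\xi)/t .
\end{equation}
The function $\Phi_\circ$ is defined by $|K_t|=|B_1|\,\Phi_\circ^{-1}(t)^n$. It is an $N$-function of one variable \cite[Section 2.3]{ACCZ}, so that $\Psi_\circ(r)=\Phi_\circ(r)/r$ is an increasing bijection of $[0,\infty)$.

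By John's theorem, every symmetric convex body has a linear image that lies between $\overline{B_1}$ and $\overline{B_{\sqrt n}}$. After a linear change of variables, the Sobolev inequality in $W^{1,1}$ therefore gives
\begin{equation}\label{sob}
\|g\|_{L^{n'}(\rn)}\le C(n)\,\Phi_\circ^{-1}(t)\int_{\rn}\|\nabla g\|_t\,dx
\end{equation}
for every $t>0$ and every compactly supported $g\in W^{1,1}(\rn)$.

Let $f^*$ be the decreasing rearrangement of $|f|$, and let $f^{**}(s)=\frac1s\int_0^sf^*$ for $s>0$. The size of the datum will be measured by
\begin{equation}\label{I}
I_f(v,\lambda)=\int_0^v s^{-1/n'}\,\Psi_\circ^{-1}\big(\lambda s^{1/n}f^{**}(s)\big)\,ds\qquad\text{for }v,\lambda>0.
\end{equation}

\subsection{Intrinsic balls and normalization}\label{sec:norm}

For $x\in\rn$ and $t,h>0$, we define the \emph{intrinsic ball}
\[
\B_t(x,h)=\{y\in\rn:\ \xi\cdot(y-x)<h\ \text{ for every }\xi\in K_t\}.
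\]
For fixed $h$, these sets shrink to $\{x\}$ as $t\to\infty$ and exhaust $\rn$ as $t\to0$.

We call $\Phi$ \emph{normalized} if $\overline{B_1}\subset K_1\subset\overline{B_{\sqrt n}}$. Given any $\Phi$ and $t$, choose a matrix $T$ with $\overline{B_1}\subset T^{\top}K_t\subset\overline{B_{\sqrt n}}$. Given also $x_0\in\rn$, $h>0$ and $m\in\R$, put $x=x_0+hTy$ and
\begin{gather*}
\hat u(y)=\frac{u(x)-m}h,\qquad \hat\Phi(\xi)=\frac{\Phi(T^{-\top}\xi)}t,\qquad \hat f(y)=\frac ht f(x),\\
\hat a(y,\xi)=\frac{T^{-1}a(x,T^{-\top}\xi)}t,\qquad \hat F(y,\xi)=\frac{F(x,T^{-\top}\xi)}t .
\end{gather*}
Then $\hat\Phi$ is normalized, and \eqref{eq} and \eqref{fun} keep their form. Conditions \eqref{a1}--\eqref{nabla} hold with the same $L$ and $p$, with $\kappa/t$ in place of $\kappa$, and with $\omega$ evaluated at the distance between the original points. The ball $\B_t(x_0,rh)$ becomes a set that contains $B_{r/\sqrt n}$ and is contained in $B_r$.

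Moreover, with $d=|\det T|^{1/n}$, one has $\hat\Psi_\circ^{-1}(\tau)=d\,\Psi_\circ^{-1}(td\tau)$ and $\hat f^{**}(s)=\frac htf^{**}((hd)^ns)$. Hence the quantity \eqref{I} formed with $\hat\Phi$ and $\hat f$ is
\begin{equation}\label{Iscale}
I_{\hat f}(v,\lambda)=h^{-1}I_f\big((hd)^nv,\lambda\big),
\end{equation}
and $(hd)^n$ is the Jacobian of the change of variables.

\subsection{Limits of normalized $N$-functions}

A sequence $\Phi_j$ \emph{epi-converges} to $\Phi_\infty$ if $\liminf_j\Phi_j(\xi_j)\ge\Phi_\infty(\xi)$ whenever $\xi_j\to\xi$, and for each $\xi$ some sequence $\xi_j\to\xi$ satisfies $\Phi_j(\xi_j)\to\Phi_\infty(\xi)$. Every sequence of nonnegative convex functions on $\rn$ has an epi-convergent subsequence. The limit is convex and lower semicontinuous, and the convergence is locally uniform in the interior of $\{\Phi_\infty<\infty\}$ \cite[Theorems 7.6 and 7.17]{RW}.

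\begin{lemma}\label{lem:limit}
Let $\Phi_j$ be normalized $N$-functions satisfying \eqref{nabla} with fixed $L,p$ and with $\kappa=\kappa_j\to0$. Then a subsequence epi-converges to an even convex function $\Phi_\infty:\rn\to[0,\infty]$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi_\infty(0)=0$, $\Phi_\infty\le1$ in $B_1$, and $\Phi_\infty(\xi)\ge1$ if $|\xi|>\sqrt n$. Moreover, $\Phi_j\to\Phi_\infty$ uniformly in $\overline{B_{1/2}}$.
\item[(ii)] $\Phi_\infty(s\xi)\le Ls^p\Phi_\infty(\xi)$ for $0<s\le1$. In particular, $|\xi|^p\le C(1+\Phi_\infty(\xi))$.
\item[(iii)] Let $U$ be open, $g_j\in W^{1,1}_\loc(U)$, $g_j\to g$ in $L^1_\loc(U)$, and $E=\liminf_j\int_U\Phi_j(\nabla g_j)\,dx<\infty$. Then $g\in W^{1,p}_\loc(U)$ and $\int_U\Phi_\infty(\nabla g)\,dx\le E$. The same is true with $\Phi_\infty$ in place of $\Phi_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (i) follows from the normalization. For (ii), apply \eqref{nabla} along a sequence $\xi_j\to\xi$ with $\Phi_j(\xi_j)\to\Phi_\infty(\xi)$.

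For (iii), let $\varrho_\ep$ be a mollifier and $U'\Subset U$. For small $\ep$, we have $\nabla(g_j*\varrho_\ep)\to\nabla(g*\varrho_\ep)$ pointwise in $U'$. Fatou's lemma and Jensen's inequality give $\int_{U'}\Phi_\infty(\nabla(g*\varrho_\ep))\,dx\le E$. By (ii), $g\in W^{1,p}_\loc(U)$. Now let $\ep\to0$, use Fatou's lemma again, and let $U'$ increase to $U$.
\end{proof}

\section{Main results}

\subsection{Notions of solution}

\begin{definition}{\rm\bf [Weak solution]}
Assume \eqref{a1} and \eqref{a2}. A function $u\in W^{1,1}_\loc(\om)$ is a weak solution to \eqref{eq} if $a(x,\nabla u)\cdot\nabla u\in L^1_\loc(\om)$ and
\begin{equation}\label{weak}
\int_\om a(x,\nabla u)\cdot\nabla\vp\,dx=\int_\om f\vp\,dx\qquad\text{for every }\vp\in C_0^\infty(\om).
\end{equation}
\end{definition}

By \eqref{a1}, both $\Phi(\nabla u)$ and $\widetilde\Phi(\frac2La(x,\nabla u))$ are then locally integrable. Equation \eqref{weak} extends to every bounded, compactly supported $\vp\in W^{1,1}(\om)$ such that $\Phi(\lambda\nabla\vp)\in L^1(\om)$ for some $\lambda>0$. Indeed, by the inequalities of Young and Jensen,
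\[
\tfrac{2\lambda}L\,|a(x,\nabla u)\cdot\nabla(\vp*\varrho_\ep)|\le\widetilde\Phi\big(\tfrac2La(x,\nabla u)\big)+\Phi(\lambda\nabla\vp)*\varrho_\ep,
\]
so that Vitali's theorem applies. All test functions used below are of this kind.

\begin{definition}{\rm\bf [Local minimizer]}
Assume \eqref{F}. A function $u\in W^{1,1}_\loc(\om)$ is a local minimizer of \eqref{fun} if $F(x,\nabla u)\in L^1_\loc(\om)$ and
\begin{equation}\label{min}
\int_{\{\vp\ne0\}}F(x,\nabla u)\,dx\le\int_{\{\vp\ne0\}}F(x,\nabla u+\nabla\vp)\,dx-\int_\om f\vp\,dx
\end{equation}
for every bounded, compactly supported $\vp\in W^{1,1}(\om)$.
\end{definition}

From now on, \eqref{nabla} is in force, and a \emph{solution} is either a weak solution or a local minimizer. If $u$ is a solution and $c\in\R$, then $c-u$ is a solution for the data $-a(x,-\xi)$, or $F(x,-\xi)$, and $-f$. Since $\Phi$ is even, these data satisfy the same assumptions.

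\subsection{Continuity}

The condition on $f$ in our main theorem is the one of \cite[Proposition 3.3]{ACCZ}.

\begin{theorem}\label{thm:cont}{\rm\bf [Continuity of bounded solutions]}
Assume that
\begin{equation}\label{fcond}
I_f(1,\lambda)<\infty\qquad\text{for every }\lambda>0.
\end{equation}
Then every bounded solution $u$ agrees a.e. with a continuous function in $\om$. If $|u|\le M$ and $\om'\Subset\om$, then $u$ has a modulus of continuity in $\om'$ that depends only on $n,p,L,\kappa,\omega,\Phi,f^*,M$ and $\mathrm{dist}(\om',\partial\om)$.
\end{theorem}

\begin{theorem}\label{thm:hold}{\rm\bf [H\"older continuity]}
Assume that $\Phi$ also satisfies \eqref{delta}. Suppose that there exists $\alpha>0$ such that, for every $\lambda>0$, $I_f(v,\lambda)=O(v^\alpha)$ as $v\to0$. Then every bounded solution belongs to $C^{0,\beta}_\loc(\om)$, where $\beta>0$ depends only on $n,p,L,c_1$ and $\alpha$.
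\end{theorem}

For the Dirichlet problem, boundedness need not be assumed.

\begin{corollary}\label{cor}{\rm\bf [Dirichlet problem]}
Let $\om$ be a bounded Lipschitz domain. Let $a$ be strictly monotone in $\xi$ and satisfy \eqref{a2},
\[
a(x,\xi)\cdot\xi\ge\Phi(\xi)\quad\text{and}\quad\widetilde\Phi\big(\tfrac2La(x,\xi)\big)\le\Phi(\xi)+\kappa.
\]
Let $f$ satisfy \eqref{fcond} and the assumption of the existence theorem \cite[Theorem 3.2]{ACCZ}. Then the weak solution to \eqref{eq} with zero boundary values, provided by that theorem, is continuous in $\om$.
\end{corollary}

Condition \eqref{fcond} is optimal here, since without it the solution to the radially symmetric model problem is unbounded \cite[Remark 3.4]{ACCZ}.

\begin{theorem}\label{thm:liou}{\rm\bf [Liouville theorem]}
If $\om=\rn$, $\kappa=0$, $\omega=0$ and $f=0$, then every bounded solution is constant.
\end{theorem}

All of these results follow from one estimate, whose constant does not depend on the anisotropy of $\Phi$.

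\begin{theorem}\label{thm:osc}{\rm\bf [Decay of the oscillation]}
There exists $\delta=\delta(n,p,L)\in(0,1)$ with the following property. Let $u$ be a solution and let $\B=\B_t(x_0,h/\delta)\subset\om$. Assume that $\osc_\B u\le h$ and
\begin{equation}\label{small}
\kappa\le\delta t,\qquad\omega(\operatorname{diam}\B)\le\delta,\qquad I_f(|\B|,1/\delta)\le\delta h .
\end{equation}
Then
\[
\osc_{\B_t(x_0,\delta h)}u\le(1-\delta)h .
\]
\end{theorem}

\begin{remark}{\rm
The proofs use only that $\omega(0^+)<\delta$, so small discontinuities in $x$ are allowed. The constant $\delta$ comes from a compactness argument and is not explicit. We make no claim for arbitrary measurable dependence on $x$, or for $N$-functions that violate \eqref{nabla}.}
\end{remark}

\section{Special instances}

\begin{ex}\rm
Let $\Phi$ be given by \eqref{ortho}, with arbitrary exponents $p_i>1$, and let $\overline p$ be their harmonic mean. Our results cover every integrand $F(\xi)$ with
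\[
\sum_{i=1}^n|\xi_i|^{p_i}\le F(\xi)\le c\Big(1+\sum_{i=1}^n|\xi_i|^{p_i}\Big),
\]
and every monotone field $a(\xi)$ with the corresponding growth. The function $\Phi_\circ(r)$ is a multiple of $r^{\overline p}$, so that \eqref{fcond} becomes
\[
\int_0^1\big(s^{\overline p/n}f^{**}(s)\big)^{\frac1{\overline p-1}}\,\frac{ds}s<\infty .
\]
If $\overline p<n$, bounded solutions are therefore continuous for $f$ in the Lorentz space $L^{\frac n{\overline p},\frac1{\overline p-1}}(\om)$. They are locally H\"older continuous for $f\in L^r(\om)$ with $r>n/\overline p$.
\end{ex}

\begin{ex}\rm
Let $F\in C^1(\rn)$ be even, convex and positive outside the origin, and suppose that
\[
pF(\xi)\le\xi\cdot\nabla F(\xi)\le qF(\xi),\qquad 1<p\le q<\infty.
\]
Choose $\Phi=F$ and $f=0$. Whatever $p$ and $q$ are, a local minimizer is locally H\"older continuous if and only if it is locally bounded. Local boundedness holds if $\frac1p-\frac1q\le\frac1{n-1}$ \cite{HS}, and fails in general \cite{Gi,Ma}. If the upper bound involving $q$ is dropped altogether, bounded minimizers are still continuous.
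\end{ex}

\begin{ex}\rm
Let $M_1,\dots,M_K$ be matrices whose kernels have trivial intersection, and let $A_1,\dots,A_K$ be $N$-functions of one variable satisfying the $\nabla_2$-condition near infinity. Powers and exponentials may be mixed freely. Set
\[
\Phi(\xi)=\sum_{k=1}^KA_k(|M_k\xi|),\qquad a_k(\xi)=\frac{A_k(|M_k\xi|)}{|M_k\xi|^2}M_k^\top M_k\xi,\qquad a(x,\xi)=\sum_{k=1}^Kb_k(x)a_k(\xi),
\]
where $1\le b_k\le b$, and the functions $b_k$ have modulus of continuity $\omega$. Each $a_k$ is monotone, and
\[
a_k(\xi)\cdot\xi=A_k(|M_k\xi|),\qquad |a_k(\xi)\cdot\eta|\le A_k(|M_k\xi|)+A_k(|M_k\eta|).
\]
Hence \eqref{a1} and \eqref{a2} hold with $L\ge2b$, and Theorem \ref{thm:cont} applies. Sums of this kind need not be equivalent to a split function in any system of coordinates, see \cite{CN}.
\end{ex}

\section{Energy estimates}

In this section $u$ is a bounded nonnegative solution. We set $\mathfrak e=a(x,\nabla u)\cdot\nabla u$ for a weak solution, and $\mathfrak e=F(x,\nabla u)$ for a local minimizer. In both cases $\mathfrak e\ge\Phi(\nabla u)$. Young's inequality and \eqref{a1} give
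\begin{equation}\label{young}
2\,a(x,\xi)\cdot(\xi-\zeta)\ge a(x,\xi)\cdot\xi-\Phi(L\zeta)-\kappa\qquad\text{for all }\xi,\zeta\in\rn.
\end{equation}
We compare $u$ with Lipschitz functions instead of multiplying it by cut-off functions. This is why no upper bound on $\Phi$ is needed.

\begin{lemma}\label{lem:energy}
Let $\phi\ge0$ be a Lipschitz function with compact support in $\om$, and let $g=(\phi-u)_+$. Given $k\ge0$ and $H>0$, put $A=\{k<g<k+H\}$. Then
\[
\int_A\mathfrak e\,dx\le\int_A\big(\Phi(L\nabla\phi)+\kappa\big)\,dx+2H\int_{\{g>k\}}|f|\,dx.
\]
\end{lemma}

\begin{proof}
The function $\vp=\min\{(g-k)_+,H\}$ has compact support, and $\nabla\vp=\chi_A(\nabla\phi-\nabla u)$. For a weak solution, insert $\vp$ in \eqref{weak} and use \eqref{young} with $\zeta=\nabla\phi$. For a local minimizer, insert $\vp$ in \eqref{min}. The integrands agree outside $A$, and $F(x,\nabla u+\nabla\vp)\le\Phi(L\nabla\phi)+\kappa$ in $A$.
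\end{proof}

For $y\in\rn$ and $\ep>0$, consider the cone
\[
\phi_{\ep,y}(x)=\big(\ep-|x-y|/L\big)_+ .
\]
The next result is a De Giorgi lemma. It is also a local counterpart of the bounds in \cite{Ci2} and \cite[Proposition 3.3]{ACCZ}.

\begin{lemma}\label{lem:dg}
Assume that $\Phi$ is normalized, $\kappa\le1$ and $\overline{B_{L\ep}(y)}\subset\om$. Let $v=|B_{L\ep}(y)\cap\{u\le\ep\}|$. Then
\[
\|(\phi_{\ep,y}-u)_+\|_{L^\infty(\om)}\le C_0v^{1/n}+C_0I_f(v,C_0),
\]
where $C_0=C_0(n)$.
\end{lemma}

\begin{proof}
Write $\phi=\phi_{\ep,y}$ and $g=(\phi-u)_+$. Then $|\{g>0\}|\le v$, and we may assume that $v>0$. For $i\ge0$ set
\[
v_i=2^{-i}v,\qquad k_i=g^*(v_i),\qquad H_i=k_{i+1}-k_i .
\]
We have $k_0=0$, $k_i\to\|g\|_{L^\infty}$ and $|\{g>k_i\}|\le v_i$. If $H_i>0$, then also $|\{g\ge k_{i+1}\}|\ge v_i/2$.

Fix $i$ with $H_i>0$, and let $A=\{k_i<g<k_{i+1}\}$. Let $r\ge\sqrt n$ and $t=\Phi_\circ(r)$. The normalization gives $t\ge1$, $\Phi(L\nabla\phi)\le1$ and $\|\nabla\phi\|_t\le1$. By \eqref{gauge} and Lemma \ref{lem:energy},
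\[
\int_A\|\nabla g\|_t\,dx\le2|A|+\frac1t\int_A\Phi(\nabla u)\,dx\le4v_i+\frac{2H_i}t\,v_if^{**}(v_i).
\]
Inequality \eqref{sob}, applied to $\min\{(g-k_i)_+,H_i\}$, then yields
\[
H_i\le Crv_i^{1/n}+CH_i\,\frac{v_i^{1/n}f^{**}(v_i)}{\Psi_\circ(r)}
\]
with $C=C(n)$. Choose $r=\max\big\{\sqrt n,\ \Psi_\circ^{-1}\big(2Cv_i^{1/n}f^{**}(v_i)\big)\big\}$. The last term is then absorbed, and $H_i\le2Crv_i^{1/n}$.

Since $v_i^{1/n}f^{**}(v_i)\le2s^{1/n}f^{**}(s)$ for $v_{i+1}<s<v_i$, we obtain
\[
H_i\le C'v_i^{1/n}+C'\int_{v_{i+1}}^{v_i}s^{-1/n'}\Psi_\circ^{-1}\big(4Cs^{1/n}f^{**}(s)\big)\,ds
\]
with $C'=C'(n)$. Summing over $i$ completes the proof.
\end{proof}

\section{Decay of the oscillation: proof of Theorem \ref{thm:osc}}

\subsection{The blow-up limit}

Suppose that, for some $n,p,L$, the statement fails with $\delta=1/j$ for every $j\ge2$. We normalize each counterexample as in Subsection \ref{sec:norm}, with $m=\inf_\B u$. This gives normalized $N$-functions $\Phi_j$ and solutions $u_j$ in $B_{j/\sqrt n}$ such that
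\begin{equation}\label{contra}
0\le u_j\le1,\qquad\inf_{B_{1/j}}u_j<\frac1j,\qquad\sup_{B_{1/j}}u_j>1-\frac1j.
\end{equation}
Their data $a_j$ or $F_j$ satisfy our assumptions with both $\kappa$ and $\omega$ replaced by the constant $1/j$. By \eqref{Iscale},
\begin{equation}\label{fj}
I_{f_j}\big(|B_{j/\sqrt n}|,j\big)\le1/j .
\end{equation}
We may assume that the $u_j$ are all weak solutions or all local minimizers.

Restricting the integral in \eqref{fj} to $(\frac12,1)$ shows that, for large $j$, we have $\frac j2f_j^{**}(1)\le(\Phi_j)_\circ(1)\le1$. Hence
\begin{equation}\label{fL1}
f_j\to0\qquad\text{in }L^1_\loc(\rn).
\end{equation}
Lemma \ref{lem:energy}, with $\phi=\min\{2,(R+2L-|x|)_+/L\}$, $k=0$ and $H=3$, shows that the energy densities of $u_j$ are bounded in $L^1(B_R)$ for every $R$. By \eqref{gauge}, so are the gradients. Passing to a subsequence, we may assume that $\Phi_j\to\Phi_\infty$ as in Lemma \ref{lem:limit}, and that
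\[
u_j\to u\qquad\text{in }L^1_\loc(\rn)\text{ and a.e. in }\rn .
\]

Let $\mathcal S$ be the set of functions $w\in W^{1,p}_\loc(\rn)$, with $0\le w\le1$, such that
\begin{equation}\label{S}
\int_{\rn}\Phi_\infty\big(\nabla\min\{w,\phi\}\big)\,dx\le\int_{\rn}\Phi_\infty(L\nabla\phi)\,dx
\end{equation}
for every compactly supported Lipschitz function $\phi$ with $0\le\phi\le1$ and $|\nabla\phi|\le\frac1{2L}$. The set $\mathcal S$ is translation invariant. By Lemma \ref{lem:limit}, it is bounded in $W^{1,p}_\loc(\rn)$ and closed in $L^1_\loc(\rn)$. Hence it is compact in $L^1_\loc(\rn)$.

We write $\tau_yw=w(\cdot+y)$. The following proposition is the only point where \eqref{a2}, or the second condition in \eqref{F}, is used.

\begin{proposition}\label{prop:lattice}{\rm\bf [Minima of translates]}
For all $y_1,\dots,y_N\in\rn$, the functions $\min_i\tau_{y_i}u$ and $\min_i\tau_{y_i}(1-u)$ belong to $\mathcal S$.
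\end{proposition}

\begin{proof}
By symmetry it suffices to consider the first function. Fix $\phi$ as in \eqref{S}, and let $G$ be its support. By Lemma \ref{lem:limit}(i), $\int\Phi_j(L\nabla\phi)\,dx\to\int\Phi_\infty(L\nabla\phi)\,dx$. We write $w_i=\tau_{y_i}u_j$, omitting the index $j$, and denote by $o(1)$ quantities that tend to $0$ as $j\to\infty$.

\smallskip
\noindent\emph{Case 1. Local minimizers.}
Set $m_{N+1}=\phi$ and $m_i=\min\{w_i,m_{i+1}\}$ for $i=N,\dots,1$, and let $\mathcal F(m)=\int_GF_j(0,\nabla m)\,dx$. The function $(m_{i+1}-w_i)_+$ is supported in $G$ and bounded by $1$. Using it as a variation of $w_i$, we obtain from \eqref{min} and \eqref{fL1} that
\[
\int_{\{w_i<m_{i+1}\}}F_j(x+y_i,\nabla m_i)\,dx\le\int_{\{w_i<m_{i+1}\}}F_j(x+y_i,\nabla m_{i+1})\,dx+o(1).
\]
Outside this set, $\nabla m_i=\nabla m_{i+1}$ a.e. By \eqref{F}, it follows that $\mathcal F(m_i)\le(1+\frac1j)^2\mathcal F(m_{i+1})+o(1)$. Therefore
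\[
\int_{\rn}\Phi_j(\nabla m_1)\,dx\le\mathcal F(m_1)\le\big(1+\tfrac1j\big)^{2N}\int_{\rn}\Phi_j(L\nabla\phi)\,dx+o(1).
\]
Since $m_1=\min\{w_1,\dots,w_N,\phi\}$, Lemma \ref{lem:limit}(iii) gives the claim.

\smallskip
\noindent\emph{Case 2. Weak solutions.}
Let $\sigma_i=a_j(x+y_i,\nabla w_i)$. The functions $\sigma_i\cdot\nabla w_i$ are bounded in $L^1_\loc$, uniformly in $j$. By \eqref{young} with $|\zeta|=1/L$, so are the fields $\sigma_i$.

Fix $\theta>0$ and regularize the minimum by setting
\[
\overline w=-\theta\log\Big(\frac1N\sum_{i}e^{-w_i/\theta}\Big),\qquad\lambda_i=\frac{e^{-w_i/\theta}}{\sum_ke^{-w_k/\theta}},\qquad\overline\sigma=\sum_i\lambda_i\sigma_i .
\]
Then $0\le\overline w-\min_iw_i\le\theta\log N$, and
\[
\nabla\overline w=\sum_i\lambda_i\nabla w_i,\qquad\nabla\lambda_i=-\theta^{-1}\lambda_i(\nabla w_i-\nabla\overline w).
\]
Define
\[
D=\sum_i\lambda_i\sigma_i\cdot(\nabla w_i-\nabla\overline w)=\frac12\sum_{i,k}\lambda_i\lambda_k(\sigma_i-\sigma_k)\cdot(\nabla w_i-\nabla w_k).
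\]
This function is locally integrable by Young's inequality. By \eqref{a2}, its negative part tends to $0$ in $L^1_\loc$ as $j\to\infty$.

Let $\vp\ge0$ be a test function. Testing the equation for $w_i$ with $\lambda_i\vp$ and summing over $i$ gives
\begin{equation}\label{soft}
\int\overline\sigma\cdot\nabla\vp\,dx\ge\frac1\theta\int D\vp\,dx-\sum_i\int|\tau_{y_i}f_j|\,\vp\,dx .
\end{equation}
Take first a fixed cut-off function $\vp$ equal to $1$ on $G$. This shows that $\limsup_j\int_G|D|\,dx\le C\theta$, with $C$ independent of $\theta$.

Take next $\vp=(\phi-\overline w)_+$. Then \eqref{soft} gives
\[
\int_{\{\overline w<\phi\}}\overline\sigma\cdot(\nabla\overline w-\nabla\phi)\,dx\le o(1).
\]
On the other hand, by \eqref{young}, \eqref{a1} and the convexity of $\Phi_j$,
\[
2\,\overline\sigma\cdot(\nabla\overline w-\nabla\phi)=2\sum_i\lambda_i\sigma_i\cdot(\nabla w_i-\nabla\phi)-2D\ge\Phi_j(\nabla\overline w)-\Phi_j(L\nabla\phi)-\tfrac1j-2D .
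\]
On $\{\overline w\ge\phi\}$ we just use that $\Phi_j(\nabla\phi)\le\Phi_j(L\nabla\phi)$. Altogether,
\[
\limsup_{j\to\infty}\int_{\rn}\Phi_j\big(\nabla\min\{\overline w,\phi\}\big)\,dx\le\int_{\rn}\Phi_\infty(L\nabla\phi)\,dx+2C\theta .
\]
The claim follows from Lemma \ref{lem:limit}(iii), applied first as $j\to\infty$ and then as $\theta\to0$.
\end{proof}

Let $X$ be the closure of $\{\tau_yu:y\in\rn\}$ in $L^1_\loc(\rn)$. It is a compact subset of $\mathcal S$, on which translations act as homeomorphisms. Since $\mathcal S$ is closed, Proposition \ref{prop:lattice} implies that
\begin{equation}\label{inf}
\inf_{y\in E}\tau_yw\in\mathcal S\quad\text{and}\quad\inf_{y\in E}\tau_y(1-w)\in\mathcal S
\end{equation}
for every $w\in X$ and every nonempty countable set $E\subset\rn$. Define
\[
Z_0=\{w\in X:\ w_*(0)=0\},\qquad Z_1=\{w\in X:\ (1-w)_*(0)=0\}.
\]

\begin{lemma}\label{lem:Z}
The sets $Z_0$ and $Z_1$ are closed, and $u\in Z_0\cap Z_1$. If $Y\subset X\setminus Z_0$ is compact, then there exists $\ep>0$ such that $w\ge\ep$ a.e. in $B_\ep$ for every $w\in Y$. The same holds for $1-w$ if $Y\subset X\setminus Z_1$ is compact.
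\end{lemma}

\begin{proof}
We deal with $Z_0$, the other case being symmetric. We claim that
\begin{equation}\label{dglim}
\|(\phi_{\ep,y}-w)_+\|_{L^\infty(\rn)}\le C_0\,|B_{L\ep}(y)\cap\{w\le\ep\}|^{1/n}
\end{equation}
for all $w\in X$, $y\in\rn$ and $\ep>0$. With respect to convergence in $L^1_\loc$, the left-hand side is lower semicontinuous in $w$, and the right-hand side is upper semicontinuous. Hence \eqref{dglim} holds for $u$ by Lemma \ref{lem:dg} and \eqref{fj}. It then passes to the translates of $u$ and to their limits.

Let $w\in X\setminus Z_0$, and choose $\ep>0$ such that $w\ge2\ep$ a.e. in $B_{L\ep}$. For every $w'\in X$ close enough to $w$, the right-hand side of \eqref{dglim}, with $w'$ in place of $w$ and $y=0$, is at most $\ep/4$. Since $\phi_{\ep,0}\ge\ep/2$ in $B_\ep$, we get $w'\ge\ep/4$ a.e. in $B_\ep$. Thus $Z_0$ is closed, and a finite covering gives the assertion about $Y$.

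If $u\notin Z_0$, the same argument, based on Lemma \ref{lem:dg} and \eqref{fj}, gives $u_j\ge\ep/4$ a.e. in $B_\ep$ for large $j$. This contradicts \eqref{contra}.
\end{proof}

\subsection{Propagation of positivity}

Let $V$ be a linear subspace of $\rn$. We write $x=(x',x'')\in V\times V^\perp$, and denote by $B'_R$ and $B''_\rho$ the balls centered at $0$ in $V$ and $V^\perp$. Their measures are taken in the respective subspaces, and a zero-dimensional ball has measure $1$. Set
\[
M_V(r)=\max\{\Phi_\infty(\xi):\ \xi\in V^\perp,\ |\xi|\le r\}\qquad\text{for }0<r\le\tfrac12 .
\]
We call $V$ \emph{terminal} if $M_V(r)=0$ for some $r$. The space $\rn$ is terminal. Since no $\Delta_2$-condition is assumed, a proper subspace may be terminal too.

\begin{lemma}\label{lem:avg}
Let $w\in\mathcal S$, $0<\lambda\le1$ and $\rho>0$, and assume that $r=L\lambda/\rho\le\frac12$. Then
\[
\limsup_{R\to\infty}\frac1{|B'_R|}\int_{B'_R\times B''_\rho}\Phi_\infty\big(\nabla\min\{w,\lambda\}\big)\,dx\le|B''_{2\rho}|\,M_V(r).
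\]
\end{lemma}

\begin{proof}
Use \eqref{S} with
\[
\phi=\frac\lambda\rho\big(\min\{\rho,\ 2\rho-|x''|,\ R+\rho-|x'|\}\big)_+ .
\]
We have $\phi=\lambda$ in $B'_R\times B''_\rho$ and $|L\nabla\phi|\le r$. Where $|x'|<R$, the gradient of $\phi$ lies in $V^\perp$, so that $\Phi_\infty(L\nabla\phi)\le M_V(r)$. The rest of the support has measure $o(|B'_R|)$, and $\Phi_\infty(L\nabla\phi)\le1$ there.
\end{proof}

\begin{proposition}\label{prop:spread}{\rm\bf [One more direction]}
Assume that $V$ is not terminal. Then there exists a unit vector $e\in V^\perp$, depending only on $\Phi_\infty$ and $V$, with the following property. If $w$ or $1-w$ belongs to $X$, and $w\ge\ep$ a.e. in $V+B_\ep$ for some $\ep>0$, then
\[
w_*(z)>0\qquad\text{for every }z\in V\oplus\R e .
\]
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of the direction.}
For $0<r\le\frac12$, convexity provides a unit vector $e_r\in V^\perp$ with $\Phi_\infty(re_r)=M_V(r)>0$. We claim that
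\begin{equation}\label{half}
\Phi_\infty(\xi)\ge M_V(r)\qquad\text{if }\xi\in V^\perp\text{ and }|\xi\cdot e_r|>r .
\end{equation}
As $\Phi_\infty$ is even, we may assume that $\xi\cdot e_r>r$. For small $s>0$, the vector $\zeta=re_r-s(\xi-re_r)\in V^\perp$ has length less than $r$. Since $(1+s)re_r=\zeta+s\xi$, convexity gives $(1+s)M_V(r)\le M_V(r)+s\Phi_\infty(\xi)$. This is \eqref{half}.

If $\xi\in V^\perp$ and $|\xi\cdot e_r|\ge2r$, we apply \eqref{half} to $s\xi$ with $s=2r/|\xi\cdot e_r|$, and use Lemma \ref{lem:limit}(ii). It follows that
\begin{equation}\label{dir}
|\xi\cdot e_r|^p\le(2r)^p\Big(1+\frac{L\,\Phi_\infty(\xi)}{M_V(r)}\Big)\qquad\text{for every }\xi\in V^\perp .
\end{equation}
Fix a sequence $r_i\to0$ such that $e_{r_i}$ converges, and call the limit $e$.

\smallskip
\noindent\emph{Step 2. If $v\in\mathcal S$ is invariant under translations in $V$, then $\{v>0\}$ is invariant, up to null sets, under translations in $\R e$.}

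We regard $v$ as a function on $V^\perp$. Fix $\rho>0$, and put $\lambda_i=\rho r_i/L$ and $g_i=\min\{v/\lambda_i,1\}$. For large $i$, Lemma \ref{lem:avg} gives
\[
\int_{B''_\rho}\Phi_\infty(\lambda_i\nabla g_i)\,dx''\le|B''_{2\rho}|\,M_V(r_i).
\]
Since $\nabla g_i\in V^\perp$, inequality \eqref{dir} yields
\[
\int_{B''_\rho}|e_{r_i}\cdot\nabla g_i|^p\,dx''\le\Big(\frac{2L}\rho\Big)^p(1+L)\,|B''_{2\rho}| .
\]
The right-hand side does not depend on $i$. Moreover, $g_i\to\chi_{\{v>0\}}$ in $L^1_\loc$, so that $e_{r_i}\cdot\nabla g_i\to\partial_e\chi_{\{v>0\}}$ in the sense of distributions. As $p>1$, we conclude that $\partial_e\chi_{\{v>0\}}\in L^p_\loc(V^\perp)$. Thus, on almost every line parallel to $e$, the function $\chi_{\{v>0\}}$ agrees a.e. with a continuous function, which must be constant.

\smallskip
\noindent\emph{Step 3. From almost every line to every line.}
Let $w$ be as in the statement. Let $E$ be a countable dense subset of $V+B_{\ep/2}$, and set $v=\inf_{y\in E}\tau_yw$. By \eqref{inf}, $v\in\mathcal S$. Translations are continuous in $L^1_\loc$, and hence
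\begin{equation}\label{below}
v\le\tau_yw\quad\text{a.e.,}\qquad\text{for every }y\in V+B_{\ep/2}.
\end{equation}
Up to null sets, $v$ is the largest function with this property. It is therefore invariant under translations in $V$.

Clearly $v\ge\ep$ a.e. in $V+B_{\ep/2}$. By Step 2, $v>0$ a.e. in $V+\R e+B_{\ep/2}$. By \eqref{below} and Fubini's theorem, almost every $x$ has the property that $w\ge v(x)$ a.e. in $B_{\ep/2}(x)$. Given $z\in V\oplus\R e$, choose such a point $x\in B_{\ep/4}(z)$ with $v(x)>0$. Then $w_*(z)\ge v(x)>0$.
\end{proof}

\subsection{Propagation of the jump}

Set $V_0=\{0\}$. As long as $V_k$ is not terminal, let $V_{k+1}=V_k\oplus\R e$, with $e$ given by Proposition \ref{prop:spread} for $V=V_k$. This produces subspaces
\[
V_0\subset V_1\subset\dots\subset V_m,\qquad 0\le m\le n,
\]
where $V_m$ is terminal.

Proposition \ref{prop:spread} cannot be iterated directly, because its hypothesis is a uniform lower bound and its conclusion is not. Minimal sets restore the uniformity. A subset of $X$ is called \emph{$V$-minimal} if it is nonempty, closed, invariant under $\tau_y$ for every $y\in V$, and has no proper subset with these properties. By compactness and Zorn's lemma, every nonempty closed $V$-invariant subset of $X$ contains a $V$-minimal set. Any translate $\tau_zY$ of a $V$-minimal set $Y$ is $V$-minimal.

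\begin{proposition}\label{prop:jump}{\rm\bf [A jump along a terminal subspace]}
The set $Z_0\cap Z_1$ contains a $V_m$-minimal set.
\end{proposition}

\begin{proof}
Let $Z$ be either $Z_0$ or $Z_1$. We prove the following statements for $0\le k<m$, by induction on $k$.
\begin{itemize}
\item[$(a_k)$] A $V_k$-minimal set that meets $Z$ is contained in $Z$.
\item[$(b_k)$] If $Y\subset Z$ is $V_k$-minimal, then $\tau_zY\subset Z$ for every $z\in V_{k+1}$.
\end{itemize}
We argue for $Z=Z_0$. For $Z_1$, replace $w$ by $1-w$.

Assume that $(b_i)$ holds for all $i<k$; this is no assumption if $k=0$. To prove $(a_k)$, let $Y$ be $V_k$-minimal and let $w\in Y\cap Z$. The set $Y_0=\{w\}$ is $V_0$-minimal. Suppose that $i<k$ and that $Y_i\subset Y\cap Z$ is $V_i$-minimal. By $(b_i)$, and since $Z$ is closed, the set
\begin{equation}\label{orbit}
\overline{\bigcup_{z\in V_{i+1}}\tau_zY_i}
\end{equation}
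is contained in $Y\cap Z$. It is closed and $V_{i+1}$-invariant, so it contains a $V_{i+1}$-minimal set $Y_{i+1}$. We end up with a $V_k$-minimal set $Y_k\subset Y\cap Z$. Minimality of $Y$ forces $Y=Y_k\subset Z$.

To prove $(b_k)$, let $Y\subset Z$ be $V_k$-minimal and let $z\in V_{k+1}$. Suppose that $\tau_zY\not\subset Z$. By $(a_k)$, the compact set $\tau_zY$ is disjoint from $Z$. By Lemma \ref{lem:Z}, there exists $\ep>0$ such that all of its elements are at least $\ep$ a.e. in $B_\ep$. Since $\tau_zY$ is $V_k$-invariant, they are at least $\ep$ a.e. in $V_k+B_\ep$. For $w\in Y$, Proposition \ref{prop:spread} now gives
\[
w_*(0)=(\tau_zw)_*(-z)>0 .
\]
This contradicts $Y\subset Z$, and the induction is complete.

Finally, start from $Y_0=\{u\}$, which lies in $Z_0\cap Z_1$ by Lemma \ref{lem:Z}. If $i<m$ and $Y_i\subset Z_0\cap Z_1$ is $V_i$-minimal, then $(b_i)$, for both $Z_0$ and $Z_1$, shows that the set \eqref{orbit} lies in $Z_0\cap Z_1$. Choose a $V_{i+1}$-minimal set $Y_{i+1}$ in it. The set $Y_m$ has the required properties.
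\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:osc}]
Let $Y\subset Z_0\cap Z_1$ be $V_m$-minimal, and let $w\in Y$. Choose $r\le\frac12$ with $M_{V_m}(r)=0$. Lemma \ref{lem:avg}, with $V=V_m$, $\lambda=1$ and $\rho=L/r\ge1$, gives
\[
\lim_{R\to\infty}\frac1{|B'_R|}\int_{B'_R\times B''_1}\Phi_\infty(\nabla w)\,dx=0 .
\]
Averaging over the centers $y\in B'_{R-1}$, we find points $y_i\in V_m$ such that $\int_{B_1(y_i)}\Phi_\infty(\nabla w)\,dx\to0$. A subsequence of $\tau_{y_i}w$ converges to some $w'\in Y$.

By Lemma \ref{lem:limit}(iii), $\Phi_\infty(\nabla w')=0$ a.e. in $B_1$. By Lemma \ref{lem:limit}(i), $|\nabla w'|\le\sqrt n$ a.e. in $B_1$, so that $w'$ is Lipschitz continuous there. Now $w'\in Z_0$ gives $w'(0)=0$, whereas $w'\in Z_1$ gives $w'(0)=1$. This contradiction shows that no sequence as in \eqref{contra} exists.
\end{proof}

\section{Continuity: proof of Theorems \ref{thm:cont}, \ref{thm:hold} and \ref{thm:liou}}

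Throughout this section, $\delta$ is the constant of Theorem \ref{thm:osc}.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Let $x_0\in\om'$ and $h_k=2M(1-\delta)^k$ for $k\ge0$. We choose levels $t_k$, and write $\B^k=\B_{t_k}(x_0,h_k/\delta)$. Intrinsic balls shrink to their center as $t\to\infty$, and $I_f(v,1/\delta)\to0$ as $v\to0$ by \eqref{fcond}. Hence the $t_k$ can be taken, one after the other, so large that $\B^0\subset\om$,
\begin{equation}\label{nest}
\B^{k+1}\subset\B_{t_k}(x_0,\delta h_k),
\end{equation}
and \eqref{small} holds with $t=t_k$, $h=h_k$ and $\B=\B^k$. This choice depends only on the quantities listed in the statement, and not on $x_0$ or $u$.

By Theorem \ref{thm:osc} and induction,
\begin{equation}\label{decay}
\osc_{\B^k}u\le h_k\qquad\text{for every }k\ge0 .
\end{equation}
Each $\B^k$ contains a Euclidean ball centered at $x_0$ whose radius does not depend on $x_0$. Since $h_k\to0$, both assertions follow.
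\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hold}]
We keep the notation of the previous proof. By \eqref{delta}, $2K_t\subset K_{c_1t}$ for large $t$. Fix an integer $\ell$ such that $2^{-\ell}\le\delta^2$ and $2^{-\ell n\alpha}\le1-\delta$, and take $t_k=c_1^{\ell k}t_0$ with $t_0$ large. Then $\B_{t_{k+1}}(x_0,h)\subset\B_{t_k}(x_0,2^{-\ell}h)$ for every $h$. This gives \eqref{nest}, and also $|\B^k|\le2^{-\ell nk}|\B^0|$. Consequently,
\[
I_f(|\B^k|,1/\delta)\le C|\B^0|^\alpha(1-\delta)^k .
\]
If $t_0$ is large enough, \eqref{small} therefore holds for all $k$, and so does \eqref{decay}.

By convexity, $K_{t_k}\subset c_1^{\ell k}K_{t_0}$. Thus $\B^k$ contains the Euclidean ball centered at $x_0$ with radius $r_0\gamma^k$, where $\gamma=(1-\delta)c_1^{-\ell}$ and $r_0>0$ is independent of $k$ and $x_0$. Now \eqref{decay} gives H\"older continuity with exponent $\beta=\log(1-\delta)/\log\gamma$.
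\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Proposition 3.3]{ACCZ}, condition \eqref{fcond} makes the solution $u$ bounded. Moreover, $\Phi(\nabla u)\in L^1(\om)$, so that $a(x,\nabla u)\cdot\nabla u\in L^1(\om)$ by Young's inequality. The assumptions on $a$ imply \eqref{a1}, and Theorem \ref{thm:cont} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liou}]
Suppose that $h=\osc_{\rn}u>0$. Condition \eqref{small} holds for every $t>0$, and hence the oscillation of $u$ over $\B_t(0,\delta h)$ is at most $(1-\delta)h$. Letting $t\to0$ gives $h\le(1-\delta)h$, a contradiction.
\end{proof}

\end{document}
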